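\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\PSL}{\mathrm{PSL}(2,\R)}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\tto}{\rightrightarrows}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Int}{int}

\title{Flat Cartan connections beyond properness:\\
locally free $\SL$-actions with prescribed fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study flat Cartan connections on non-proper Lie groupoids over closed manifolds, and the related problem of recognizing orbit foliations. We show that a nearly flat connection along a foliation by surfaces can be corrected to a flat one, provided the leaves have enough topology. It follows that such a foliation carries transversely smooth hyperbolic metrics, unique up to deformation, and that its bundle of tangent directions is foliated by the orbits of a smooth $\PSL$-action. As an application we prove that every finitely presented group is the fundamental group of a closed $5$-manifold on which $\PSL$ acts smoothly and locally freely. In particular, a non-compact simple Lie group can act locally freely on a closed simply connected manifold. Five is the least dimension in which this happens.
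\end{abstract}

\tableofcontents

\section*{Introduction}

A \emph{Cartan connection} on a Lie groupoid $\varGamma\tto M$ is a distribution on $\varGamma$ that is complementary to the source fibers and forms a subgroupoid of $T\varGamma$. It is \emph{flat} if it is integrable. Flat Cartan connections are also called pseudo-actions \cite{Blaom,Tang}, the model being the horizontal foliation of an action groupoid. In \cite{Tre1}, Trentinaglia asks when a groupoid admits Cartan connections, when two of them can be deformed into each other, and what the answers become for flat connections. He pursues the first two questions for proper groupoids, there and in \cite{Tre2,Tre3}. He sets the third aside, observing that it appears to call for a counterpart of the foliation theory of Haefliger and Thurston \cite{Hae,Thu}. Among the problems to which these questions are relevant, he names that of deciding whether a foliation consists of the orbits of a Lie group action.

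This paper deals with the third question over closed manifolds. If the base is closed and simply connected, the question is one about group actions: a groupoid with simply connected source fibers and a flat Cartan connection is then an action groupoid \cite[Corollary~3.12]{CSS}. If the groupoid is also proper, the group is compact. Anything new must therefore come from non-proper groupoids. The basic test case is the monodromy groupoid of a foliation, where one is asking for a locally free action:
\begin{quote}
\em Can a non-compact simple Lie group act locally freely on a closed simply connected manifold?
\end{quote}

Much points to a negative answer. Such groups do act on simply connected flag manifolds, but with large stabilizers. The locally free examples known to us, such as homogeneous spaces of lattices and actions induced from lattices, all have infinite fundamental group. Gromov proved that the fundamental group is infinite whenever the action is analytic and preserves a volume and a rigid analytic geometric structure \cite{Gro}; Zimmer obtained related conclusions in higher rank from an ``engaging'' hypothesis \cite{Zim}. The exotic actions of Katok--Lewis and Benveniste \cite{KL,BF}, which are obtained by surgery along closed orbits, also live on manifolds with large fundamental group. Finally, in codimension one there is a Cartan--Hadamard theorem for foliations with non-positively curved leaves \cite{Stu}.

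We show that the answer is nevertheless positive. In fact, locally free actions of $\PSL$ impose no restriction at all on the fundamental group, already in dimension five (Theorem~\ref{thm:main}). To our knowledge, no simply connected example was known before.

The proof has an analytic half and a topological half. The analytic half is a flat counterpart of the theorem in \cite{Tre1} that nearly multiplicative connections can be made multiplicative. Averaging is not available, and we use the topology of the leaves in its place: curvature can be absorbed in a handle. The starting point is the theorem of Candel and Verjovsky \cite{Can,Ver}, which uniformizes the leaves of a foliation by hyperbolic surfaces. The resulting metric is in general only known to be continuous across the leaves, so it produces only a continuous action. We make the action smooth (Theorem~\ref{thm:unif}). The topological half removes the singular points of Lefschetz fibrations without creating any fundamental group.

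Several ideas come from elsewhere. Correcting curvature with compact support, when an adjoint operator has no kernel, is the mechanism of Corvino's gluing theorem \cite{Cor}. The linear operator we use for this purpose is Bogovski\u\i's \cite{Bog,CM}. It is classical that small spheres around a singular point in the Poincar\'e domain are transverse to the leaves \cite{Guc}, and doubling a foliation along a transverse boundary is a standard device. The way we encode a group presentation by curves on a surface follows \cite{Gom,ABKP}. The new topological ingredient is a simply connected ``cap'' with a \emph{single} transverse boundary component (\S\ref{sec:cap}).

We do not obtain a full analogue of Thurston's theorem, which would decide which closed manifolds carry such actions. Our method is confined to groups locally isomorphic to $\SL$, and our actions preserve no volume form. See \S\ref{sec:more} for these points.

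\subsection*{General conventions}

Manifolds are Hausdorff and second countable. Manifolds, foliations, actions and metrics are smooth, meaning $C^\infty$, unless we say otherwise. In particular a smooth leafwise object is smooth in the transverse directions as well. An action is \emph{locally free} if all its stabilizers are discrete. A \emph{surface foliation} is a foliation with oriented two-dimensional leaves. When the manifold has a boundary, the foliation is tangent to it, except for the pieces that we are about to glue along a transverse boundary. A set is \emph{saturated} if it is a union of leaves. A metric is \emph{hyperbolic} if it has curvature $-1$. On a compact manifold, $\|\cdot\|$ denotes the supremum norm for some fixed auxiliary metrics.

\section{Outline}\label{sec:outline}

Let $\F$ be a surface foliation of a compact manifold $M$. We write $\hat M\to M$ for the circle bundle of directions (rays) in $T\F$, and $\hat\F$ for the three-dimensional foliation of $\hat M$ by the preimages of the leaves. A leafwise metric identifies $\hat M$ with the bundle of oriented orthonormal frames of $T\F$.

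If the metric is hyperbolic, each leaf of $\hat\F$ has the form $\varLambda\backslash\PSL$. Thus $\PSL$ acts locally freely on $\hat M$, with orbit foliation $\hat\F$. The generators of the action are the vector fields dual to the solder and Levi-Civita forms, so the action is smooth if the metric is. It identifies the monodromy groupoid of $\hat\F$ with an action groupoid of the universal cover of $\PSL$. In this way it gives that groupoid a flat Cartan connection.

\subsection*{Flattening}

A compact connected subsurface $\varSigma$ of a leaf is \emph{without holonomy} if every loop in $\varSigma$ has trivial holonomy germ. Let $P\to M$ be a principal bundle whose structure group is a Lie group. A \emph{leafwise connection} $A$ on $P$ is a connection defined only in the directions of $\F$. Its curvature $F_A$ is a leafwise two-form with values in $\ad P$.

\begin{thm}[Flattening Theorem]\label{thm:flat}
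Let $A_0$ be a flat leafwise connection on $P$ which is smooth along each leaf and continuous on $M$. Let $Z\subset U\subset M\smallsetminus\partial M$, with $Z$ compact and $U$ open. Suppose that every point of $Z$ is interior to a compact connected subsurface $\varSigma\subset U$ of its leaf such that $\varSigma$ is without holonomy and $(\ad P)^*$ has no non-zero $A_0$-parallel section over $\varSigma$.

Then there are constants $\delta,c>0$ with the following property. For every smooth leafwise connection $A$ such that
\[
\|A-A_0\|\le\delta,\qquad \|F_A\|\le\delta,\qquad F_A=0\text{ outside }Z,
\]
there is a smooth flat leafwise connection $A'$ which equals $A$ outside $U$ and satisfies $\|A'-A\|\le c\|F_A\|$.
\end{thm}

The proof is in \S\ref{sec:flat}.

\subsection*{Smooth uniformization}

\begin{defn}\label{defn:ample}
A leaf $L$ is \emph{ample} if it contains a compact connected subsurface $\varSigma$ without holonomy such that the image of $\pi_1(\varSigma)$ in $\pi_1(L)$ is non-abelian.
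\end{defn}

By a \emph{handle} we mean a one-holed torus without holonomy. A leaf $L$ that contains a handle is ample unless it is a torus. Indeed, the fundamental group of the handle injects into $\pi_1(L)$ unless the complement of the handle is a disk.

The next result solves, for this class of groupoids and connections, the flat version of the extension problem posed in \cite[\S1]{Tre1}.

\begin{thm}[Smooth Uniformization Theorem]\label{thm:unif}
Let $\F$ be a surface foliation of a compact manifold $M$. Let $C$ and $C'$ be closed saturated sets, possibly empty, with $\partial M\subset C\subset\Int C'$. Suppose that every leaf outside $C$ is ample. Let $g$ be a smooth leafwise metric which is hyperbolic on $C'$. Then there is a smooth leafwise hyperbolic metric on $M$ which coincides with $g$ on $C$.
\end{thm}

\begin{cor}\label{cor:unif}
Let $\F$ be a surface foliation of a closed manifold, all of whose leaves are ample.
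\begin{enumerate}
\item[\upshape(a)] The foliation $\hat\F$ is the orbit foliation of a smooth locally free action of $\PSL$. Hence its monodromy groupoid admits flat Cartan connections.
\item[\upshape(b)] Every smooth family of leafwise hyperbolic metrics parametrized by $S^{k-1}$ extends to such a family over the $k$-ball. In particular, any two of the flat Cartan connections defined by such metrics can be deformed into each other through flat Cartan connections.
\end{enumerate}
\end{cor}

Both results are proved in \S\ref{sec:unif}.

\subsection*{Applications}

\begin{thm}\label{thm:main}
Let $\pi$ be a finitely presented group. There exist closed connected $5$-manifolds $M$ and $W$, both with fundamental group $\pi$, such that
\begin{enumerate}
\item[\upshape(a)] $M$ carries a smooth surface foliation with a smooth leafwise hyperbolic metric;
\item[\upshape(b)] $W$ carries a smooth locally free action of $\PSL$.
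\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
There is a closed simply connected $n$-manifold with a smooth locally free action of $\SL$ if and only if $n\ge5$.
\end{cor}

The construction occupies \S\S\ref{sec:nodes}--\ref{sec:main}. We start from a Lefschetz fibration with fundamental group $\pi$. Near each singular fiber we make the leaves spiral, so that a small sphere around the node becomes transverse to them, and we remove the ball it bounds. One could close up the result by doubling, but with $m$ spheres this would add a free group of rank $m-1$ to the fundamental group. Instead we close each sphere separately, after crossing with a circle, by a simply connected cap. The cap comes from the family of curves $y^2=x^6+ax+b$. All leaves of the resulting foliation are ample, and Theorem~\ref{thm:unif} does the rest.

\section{First examples}\label{sec:first}

\begin{exmp}[Surface bundles]\label{exmp:bundle}
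Consider a smooth bundle of closed Riemann surfaces of genus at least two. The fiberwise Poincar\'e metric is smooth, by the implicit function theorem applied to the equation for the conformal factor. No such bundle is simply connected: the image of $\pi_2$ of the base in $\pi_1$ of the fiber is central, hence trivial.
\end{exmp}

\begin{exmp}[Minimal foliations]
Let $\F$ be a surface foliation of positive codimension of a closed manifold, with all leaves dense. Suppose that one leaf contains a handle. The handle has a product neighborhood, which every leaf meets. So every leaf contains a handle and, being non-compact, is ample. Since the generic leaf has no holonomy \cite{EMT}, Corollary~\ref{cor:unif} applies whenever the generic leaf is not planar.
\end{exmp}

\begin{exmp}[Open manifolds]
Without compactness there are no transverse obstructions. Every pseudogroup generated by countably many diffeomorphisms $h_i\colon U_i\to V_i$ between open subsets of a manifold $T$ is the holonomy pseudogroup of a locally free $\PSL$-action. This follows from a Schottky construction.

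Choose closed half-planes $H_i^\pm$ in the hyperbolic plane $\mathbb H$, at mutual distance at least one. Let $H_i^\pm(r)\subset H_i^\pm$ be obtained by pushing $H_i^\pm$ a distance $r$ along a geodesic perpendicular to its boundary. Choose smooth proper functions $r_i\colon U_i\to[0,\infty)$. For $y\in U_i$, remove from $T\times\mathbb H$ the interiors of
\[
\{y\}\times H_i^+(r_i(y))\qquad\text{and}\qquad\{h_i(y)\}\times H_i^-(r_i(y)),
\]
and glue the two boundary geodesics by an orientation-preserving isometry that depends smoothly on $y$. The glued hypersurfaces are closed because the $r_i$ are proper, so the result is a Hausdorff manifold. Its leaves are hyperbolic, and they are complete because the glued sides stay at distance at least one. The holonomy is generated by the $h_i$. The difficulty in Theorem~\ref{thm:main} thus lies in compactness.
\end{exmp}

\begin{exmp}[Low dimensions]\label{exmp:low}
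A closed simply connected manifold of dimension $n\le4$ has no locally free $\SL$-action. This is clear for $n<3$. For $n=3$ the manifold would be the universal cover of $\SL$, which is not compact. For $n=4$ the Euler characteristic is $2+b_2>0$, so every vector field has a zero.
\end{exmp}

\section{The flattening theorem}\label{sec:flat}

We keep the hypotheses of Theorem~\ref{thm:flat}. The main step removes the curvature near one point without creating any elsewhere.

\begin{lem}\label{lem:box}
For every $x\in Z$ there are constants $\delta_x,c_x>0$ and a smooth function $\chi\colon M\to[0,1]$, equal to $1$ near $x$, with the following property. If $A$ is a smooth leafwise connection with $\|A-A_0\|\le\delta_x$ and $\|F_A\|\le\delta_x$, then there is a smooth leafwise one-form $a$ with values in $\ad P$ and support in $U$ such that
\begin{equation}\label{eqn:cut}
F_{A+a}=(1-\chi)F_A,\qquad\|a\|\le c_x\|F_A\|.
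\end{equation}
\end{lem}

\begin{proof}
Let $\varSigma\ni x$ be as in the theorem. Since $\varSigma$ is compact and without holonomy, it has a product neighborhood $\varSigma^+\times D\subset U$. Here $\varSigma^+$ is an open surface containing $\varSigma$, the set $D$ is an open ball, $\varSigma=\varSigma\times\{0\}$, and each $\varSigma^+\times\{y\}$ lies in a leaf. We identify $P$ over this neighborhood with the pullback of its restriction to $\varSigma^+\times\{0\}$. A leafwise connection $A$ then becomes a family $A(y)$ of connections on one bundle over $\varSigma^+$.

Let $\nabla$ be the flat connection that $A_0(0)$ induces on the adjoint bundle. Let $\Omega^j_k$ be the Banach space of $\ad P$-valued $j$-forms on $\varSigma^+$ of Sobolev class $W^{k,4}$ that vanish outside $\varSigma$. By Lemma~\ref{lem:inverse} in the appendix there is an operator $R$ with $d_\nabla R=\mathrm{id}$ which is bounded from $\Omega^2_k$ to $\Omega^1_{k+1}$ for every $k\ge0$. Since $W^{1,4}\subset C^0$, there is $c_1>0$ such that, for $f,f'\in\Omega^2_0$ and every continuous one-form $\alpha$,
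\[
\|[\alpha\wedge Rf]\|_{L^4}\le c_1\sup\nolimits_\varSigma|\alpha|\;\|f\|_{L^4},\qquad
\|[Rf\wedge Rf']\|_{L^4}\le c_1\|f\|_{L^4}\|f'\|_{L^4}.
\]
Put $\varepsilon=1/(4c_1)$. By continuity of $A_0$, we may shrink $D$ so that $|A_0(y)-A_0(0)|\le\varepsilon/2$ on $\varSigma$ for all $y\in D$. Choose $\chi$ with compact support in $\Int\varSigma\times D$, equal to $1$ near $x$. Write $\alpha(y)=A(y)-A_0(0)$. If $\delta_x$ is small enough, then for all $y\in D$
\[
\sup\nolimits_\varSigma|\alpha(y)|\le\varepsilon,\qquad\|(\chi F_A)(y)\|_{L^4}\le\varepsilon/4 .
\]

We look for $a$ in the form $a(y)=Rf(y)$. Since
\[
F_{A+a}=F_A+d_\nabla a+[\alpha\wedge a]+\tfrac12[a\wedge a],
\]
the equation in \eqref{eqn:cut} is equivalent to $f(y)=\varPhi(y,f(y))$, where
\[
\varPhi(y,f)=-(\chi F_A)(y)-[\alpha(y)\wedge Rf]-\tfrac12[Rf\wedge Rf].
\]
On the ball of radius $\varepsilon$ in $\Omega^2_0$, the map $\varPhi(y,\cdot)$ has Lipschitz constant at most $2c_1\varepsilon=\frac12$, and it moves the origin by at most $\varepsilon/4$. So it has a unique fixed point $f(y)$ in this ball, and
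\begin{equation}\label{eqn:fixed}
\|f(y)\|_{L^4}\le2\|(\chi F_A)(y)\|_{L^4}\le\varepsilon/2 .
\end{equation}
This gives the estimate in \eqref{eqn:cut}.

It remains to check smoothness. By the implicit function theorem, $f\colon D\to\Omega^2_0$ is smooth. Because $R$ gains one derivative and $W^{k+1,4}$ is an algebra, $\varPhi$ is a smooth map $D\times\Omega^2_k\to\Omega^2_{k+1}$ for every $k\ge0$. The identity $f(y)=\varPhi(y,f(y))$ then shows by induction that $f\colon D\to\Omega^2_k$ is smooth for all $k$. Hence $a$ is smooth on $\varSigma^+\times D$. It vanishes outside $\varSigma\times D$. By \eqref{eqn:fixed} it also vanishes for $y$ outside the projection of the support of $\chi$ to $D$, which is compact. Its extension by zero is therefore smooth on $M$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:flat}}

Choose $x_1,\dots,x_N\in Z$ so that the sets $\{\chi_i=1\}$ of the corresponding functions cover $Z$. Put $c=\sum_ic_{x_i}$, and choose $\delta$ with $(1+c)\delta\le\min_i\delta_{x_i}$. Apply the lemma at $x_1,\dots,x_N$ in turn. No step increases the norm of the curvature, and the steps together move the connection by at most $c\|F_A\|$. So the hypotheses of the lemma hold at each step. The final connection has curvature $\prod_i(1-\chi_i)\,F_A=0$. \qed

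\section{Smooth uniformization}\label{sec:unif}

We shall use the following theorem of Candel \cite{Can}; see also \cite{Ver,Ghy}.

\begin{quote}
\em Let a compact space be laminated by surfaces and endowed with a leafwise Riemannian metric $g$. Suppose that every leaf is conformally covered by the disk. Then the function $u$ for which $e^{2u}g$ is complete and hyperbolic on each leaf is continuous.
\end{quote}

This applies to surface foliations of compact manifolds, with or without boundary. On each plaque, $u$ solves $\Delta_gu=\kappa_g+e^{2u}$, where $\kappa_g$ is the Gauss curvature. By interior elliptic estimates and the Arzel\`a--Ascoli theorem, all the leafwise derivatives of $u$ are continuous as well.

\subsection*{Metrics and connections}

Let $G=\PSL$, and let $K\subset G$ be the rotation subgroup. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and identify $\mathfrak p$ with the Euclidean plane so that $G/K$ is hyperbolic. The conformal class of $g$ makes $\hat M$ a principal $K$-bundle. Put $P=\hat M\times_KG$. Restriction to $\hat M\subset P$ identifies leafwise connections on $P$ with sums $\gamma+\vartheta$, where $\gamma$ is a leafwise connection on $\hat M$ and $\vartheta$ is a leafwise one-form with values in $\hat M\times_K\mathfrak p$.

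A metric $e^{2v}g$ determines such a connection $A[v]$, with $\gamma$ its Levi-Civita form and $\vartheta$ its solder form. This connection depends continuously on $v$ and its first leafwise derivatives. By the structure equations, the curvature of $A[v]$ is $\kappa+1$ times the area form, multiplied by a generator of $\mathfrak k$. Here $\kappa$ is the Gauss curvature of $e^{2v}g$.

Conversely, let $\gamma+\vartheta$ be flat, and suppose that $\vartheta\colon T\F\to\hat M\times_K\mathfrak p$ is an isomorphism. Then $\vartheta$ defines a leafwise metric. The $\mathfrak p$-component of the flatness equation says that $\gamma$ is its Levi-Civita form, and the $\mathfrak k$-component says that it is hyperbolic.

\subsection*{Proof of Theorem~\ref{thm:unif}}

The leaves in $C'$ are complete and hyperbolic for $g$. The other leaves have non-abelian fundamental group. So all leaves are conformally covered by the disk, and Candel's theorem provides a function $u$. A conformal class contains at most one complete hyperbolic metric, hence $u=0$ on $C'$. The connection $A_0=A[u]$ is flat, smooth along the leaves, and continuous.

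We check the hypothesis of Theorem~\ref{thm:flat} for $Z=M\smallsetminus\Int C'$ and $U=M\smallsetminus C$. Let $x\in Z$. Its leaf $L$ lies in $U$ and is ample. After an isotopy of $L$, the subsurface $\varSigma$ of Definition~\ref{defn:ample} has $x$ in its interior. The monodromy of $A_0$ on $L$ is the holonomy of a complete hyperbolic structure, so it is an injective homomorphism $\pi_1(L)\to G$. The image of $\pi_1(\varSigma)$ in $G$ is therefore non-abelian. But the stabilizer in $G$ of a non-zero element of $\mathfrak g^*\cong\mathfrak g$ is a one-parameter subgroup. Thus $(\ad P)^*$ has no non-zero parallel section over $\varSigma$.

Next we approximate $u$ by smooth functions $u_n$ that vanish on $C'$, uniformly together with the leafwise derivatives of order at most two. By a partition of unity it is enough to treat a summand $v$ with compact support in a foliation chart $B\times D$, where $B$ is the plaque. In this chart $C'$ is a set $B\times D'$ with $D'$ closed. The map $y\mapsto v(\cdot,y)$ is continuous into $C^2(B)$ and vanishes on $D'$. Take a fine partition of unity $\{\psi_j\}$ on $D$, and points $y_j\in\operatorname{supp}\psi_j$, with $y_j\in D'$ whenever $\operatorname{supp}\psi_j$ meets $D'$. Then $\sum_j\psi_j(y)\,v(\cdot,y_j)$ is an approximation of the required kind.

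The connections $A[u_n]$ are smooth and converge uniformly to $A_0$. Their curvatures vanish on $C'$ and tend uniformly to zero. For large $n$, Theorem~\ref{thm:flat} gives smooth flat connections $A_n'$ which equal $A[u_n]=A[0]$ on $C$ and converge uniformly to $A_0$. The $\mathfrak p$-component of $A_0$ is an isomorphism, so the same is true of $A'_n$ for large $n$. The metric that it defines is smooth and hyperbolic, and it equals $g$ on $C$. \qed

\subsection*{Proof of Corollary~\ref{cor:unif}}

For (a), take $C=C'=\emptyset$. For (b), let $B^k$ be the closed unit ball, and foliate $M\times B^k$ by the leaves $L\times\{s\}$, all of which are ample. Extend the given family radially over $\frac12\le|s|\le1$, and then in any way to a smooth family of leafwise metrics over $B^k$. Apply the theorem with $C=\{|s|\ge\frac34\}$ and $C'=\{|s|\ge\frac12\}$. \qed

\section{Opening the nodes}\label{sec:nodes}

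Fix $0<\delta<1$, and put
\[
D=\{t\in\C:|t|<\delta\},\qquad N=\{(z,w)\in\C^2:|z|<2,\ |w|<2,\ |zw|<\delta\}.
\]
Let $\varSigma'$ be the complement of two disjoint closed disks in a closed connected oriented surface of positive genus. Parametrize collars of its two ends, compatibly with the orientation, by the annuli $1<|z|<2$ and $1<|w|<2$, the ends being at $|z|=1$ and $|w|=1$. Glue $N$ to $\varSigma'\times D$ by $(z,w)\mapsto(z,zw)$ where $|z|>1$, and by $(z,w)\mapsto(w,zw)$ where $|w|>1$. We call the resulting $4$-manifold $\T$ a \emph{nodal tube}. It comes with a proper map $t\colon\T\to D$, equal to $zw$ on $N$.

Consider a Lefschetz fibration of genus at least two, and a fiber with a single node whose vanishing cycle is non-separating. A neighborhood of this fiber is a nodal tube, for every small enough $\delta$. This is the usual normal form. The Morse lemma gives the coordinates $z,w$, and Ehresmann's theorem trivializes the rest of the fibration; see \cite[\S8.2]{GS}.

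Let $R_z$ and $\varTheta_z$ be the real vector fields on $\C$ that generate $z\mapsto e^sz$ and $z\mapsto e^{is}z$. We use the same notation for $w$ and $t$. Fix a smooth function $\rho\colon[0,\delta)\to[0,1]$ which equals $1$ on $[0,\delta/4]$ and $0$ on $[\delta/2,\delta)$. Let $B\subset N$ be the open ball $|z|^2+|w|^2<\delta/4$, and put $\T_0=\T\smallsetminus B$.

\begin{lem}\label{lem:node}
There is a surface foliation of $\T\smallsetminus\{0\}$ with the following properties.
\begin{enumerate}
\item[\upshape(a)] Where $|t|\ge\delta/2$, its leaves are the fibers of $t$. Its tangent bundle is homotopic to $\ker dt$ by a homotopy that is constant on this region.
\item[\upshape(b)] Near $\overline B\smallsetminus\{0\}$ it does not depend on $\varSigma'$, and it is transverse to the sphere $\partial B$.
\item[\upshape(c)] Every leaf of its restriction to $\T_0$ contains a handle. Such a leaf is either a regular fiber of $t$, or a surface of infinite genus, or the leaf $\{t=0\}\cap\T_0$.
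\end{enumerate}
\end{lem}

\begin{proof}
On $N$ consider the vector fields
\begin{equation}\label{eqn:fields}
X_1=R_z-R_w,\qquad X_2=\varTheta_z-\varTheta_w+\rho(|zw|)\,R_w .
\end{equation}
They commute, since $X_1$ preserves $zw$. They are linearly independent away from the origin: project to the $z$-plane where $z\ne0$, and to the $w$-plane where $w\neq0$. Under $t$ they project to $0$ and to $V=\rho(|t|)R_t$ respectively. In the coordinates $(z,t)$ on $|z|>1$, they span the same oriented plane as $R_z$ and $\varTheta_z+V$. In the coordinates $(w,t)$ on $|w|>1$, they span the same oriented plane as $R_w$ and $\varTheta_w-V$.

Choose a compact subsurface $H^+\subset\varSigma'$ with one boundary circle, disjoint from the collars, whose complement is a pair of pants. Let $H\subset H^+$ be a one-holed torus. There is a smooth map $\phi\colon\varSigma'\to S^1$ which equals $z/|z|$ on the first collar, equals $\bar w/|w|$ on the second, and is constant near $H^+$. Indeed, the prescribed degrees on the three boundary circles of the pair of pants are $-1$, $1$ and $0$, and they add up to zero. Put $\eta=d\arg\phi$. On $\varSigma'\times D$ take the plane field
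\[
\{\xi+\eta(\xi)V:\xi\in T\varSigma'\}.
\]
It is integrable because $\eta$ is closed. On the two collars $\eta$ equals $d\arg z$ and $-d\arg w$, so this plane field agrees with \eqref{eqn:fields} there. This defines the foliation.

Property (a) follows on replacing $\rho$ by $s\rho$, for $0\le s\le1$.

Near $\overline B$ we have $\rho(|zw|)=1$. There the vector field
\[
Y=\tfrac12X_1+X_2=\varTheta_z-\varTheta_w+\tfrac12(R_z+R_w)
\]
is tangent to the leaves and satisfies $Y(|z|^2+|w|^2)=|z|^2+|w|^2$. This proves (b).

For (c), start from a point of $N\smallsetminus B$ with $|z|\ge|w|$, and follow $X_1$. The function $|z|^2+|w|^2$ does not decrease along this path, so the path stays outside $B$, and it reaches $|z|>1$. If $|w|\geq|z|$, follow $-X_1$ instead. Thus every leaf in $\T_0$ meets $\varSigma'\times D$.

The field $V$ is complete, so the leaves of $\varSigma'\times D$ are coverings of $\varSigma'$, with monodromy given by the flow of $V$. Since $\eta=0$ near $H$, each of them contains some $H\times\{t\}$, and this is a handle. If $t=0$, the leaf is $\{t=0\}\cap\T_0$. If $\rho(|t|)=0$, it is a regular fiber. In the remaining case the flow of $V$ moves $t$ freely. The covering is then infinite cyclic, and it contains infinitely many disjoint copies of $H$.
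\end{proof}

\subsection*{Gluing}

The flow of $Y$ preserves the foliation, because $Y$ is tangent to it. It identifies a neighborhood of $\partial B$ with $\partial B\times(-\varepsilon,\varepsilon)$, and the foliation with the product of a one-dimensional foliation of $\partial B$ and the interval. The reflection $(p,s)\mapsto(p,-s)$ preserves this foliation and reverses the orientation of the leaves. By Lemma~\ref{lem:node}(b), any two pieces $\T_0$ and $\T_0'$, built with the same $\delta$ and $\rho$, can therefore be glued along $\partial B$. The result has a smooth surface foliation, once we reverse the orientation of the leaves in $\T_0'$.

\begin{lem}\label{lem:glue}
All leaves of $\T_0\cup_{\partial B}\T_0'$ are ample.
\end{lem}

\begin{proof}
Every leaf contains a handle, so we need only exclude tori. Regular fibers have genus at least two. The two leaves $\{t=0\}$ are glued to each other, and their union contains two disjoint handles. Every other leaf has infinite genus.
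\end{proof}

\section{A simply connected cap}\label{sec:cap}

Let $p\colon\mathcal X\to\C^2\smallsetminus\{0\}$ be the family of compact curves
\[
y^2=x^6+ax+b,\qquad(a,b)\ne(0,0).
\]
The points at infinity are described by the chart $\xi=1/x$, $v=y/x^3$, in which the equation reads $v^2=1+a\xi^5+b\xi^6$. They form two sections $\xi=0$, $v=\pm1$, along which $p$ is a submersion. On the affine part we can solve for $b$, so that $(x,y,a)$ are coordinates. Thus $\mathcal X$ is a complex manifold of dimension three.

The group $\C^*$ acts on $\mathcal X$ and on the base by
\[
\tau\cdot(a,b,x,y)=(\tau^5a,\tau^6b,\tau x,\tau^3y).
\]
It fixes $v$ and sends $\xi$ to $\tau^{-1}\xi$. We put $E=\mathcal X/\R_{>0}$. This is a closed $5$-manifold, with an action of $S^1$ and an equivariant map to $(\C^2\smallsetminus\{0\})/\R_{>0}\cong S^3$. The circle acts on this sphere without fixed points. It acts freely except on the two \emph{exceptional orbits} $\{a=0\}$ and $\{b=0\}$.

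\subsection*{The singular fibers}

The critical points of $p$ form the curve $y=0$, $a=-6x^5$, $b=5x^6$, with $x\ne0$. This curve is a single free $\C^*$-orbit, and $p$ is injective on it. So each singular fiber has one singular point, and the critical set in $E$ is a single circle. The other fibers, including those over the exceptional orbits, are smooth curves of genus two.

A small disk around $b=5$ in the line $a=-6$ is a slice for the action on the base. Over this slice, $p$ is given on the affine part by the function $b=y^2-x^6+6x$, which has a non-degenerate critical point at $(x,y)=(1,0)$. The singular fiber is
\[
y^2=(x-1)^2(x^4+2x^3+3x^2+4x+5),
\]
whose normalization is connected and has genus one. Hence the union of the singular fibers of $E$ has a neighborhood $S^1\times\T$, where $\T$ is a nodal tube and $S^1$ acts on the first factor. We choose $N\subset\T$ inside the affine part.

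\begin{defn}
The \emph{cap} is $E_0=E\smallsetminus(S^1\times B)$. On $S^1\times\T_0$ we foliate each $\{\theta\}\times\T_0$ as in Lemma~\ref{lem:node}. Elsewhere we use the fibers of $E\to S^3$.
\end{defn}

This surface foliation is $S^1$-invariant, and the $S^1$-orbits are nowhere tangent to it. It is transverse to the boundary $S^1\times S^3$, which is \emph{connected}. Let $\hat E_0$ be its bundle of directions.

\begin{lem}\label{lem:cap}
\begin{enumerate}
\item[\upshape(a)] $E_0$ is simply connected.
\item[\upshape(b)] The circle acts freely on $\hat E_0$, and $\hat E_0/S^1$ is simply connected.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The cap is homotopy equivalent to the complement $\mathcal X'$ of the critical curve in $\mathcal X$. In the coordinates $(x,y,a)$, the affine part of $\mathcal X'$ is
\[
\C^3\smallsetminus\bigl(\{a=0,\ y^2=x^6\}\cup\{y=0,\ a=-6x^5\}\bigr).
\]
The removed set has real codimension four, so the affine part is simply connected. Its complement in the connected manifold $\mathcal X'$ is a submanifold of real codimension two. Hence its fundamental group maps onto that of $\mathcal X'$.

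(b) A non-trivial $\tau\in S^1$ can fix a point of $E_0$ only over an exceptional orbit. It then acts on the fiber as an automorphism of finite order, which is not the identity because it sends $x$ to $\tau x$. Such an automorphism is an orientation-preserving isometry of the Poincar\'e metric, so it fixes no tangent direction. The action on $\hat E_0$ is therefore free.

By (a), $\pi_1(\hat E_0)$ is generated by a fiber of $\hat E_0\to E_0$. The group $\pi_1(\hat E_0/S^1)$ is a quotient of it. So it suffices to show that such a fiber is null-homotopic in $\hat E_0/S^1$.

By Lemma~\ref{lem:node}(a), $\hat E_0$ is equivariantly isomorphic to the bundle of directions tangent to the fibers of $E\to S^3$. Restrict that bundle to the section $\xi=0$, $v=1$, which is an invariant copy of $S^3$ in $E_0$. The coordinate $\xi$ identifies the restriction with $S^3\times S^1$, where $\tau$ acts on the second factor as multiplication by $\tau^{-1}$. The quotient $(S^3\times S^1)/S^1$ is a $3$-sphere. The fibers over the section map into this sphere, so they are null-homotopic.
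\end{proof}

\section{Actions with prescribed fundamental group}\label{sec:main}

\subsection*{Proof of Theorem~\ref{thm:main}}

\noindent\emph{(Step 1; A fibration with fundamental group $\pi$.)} Write $\pi=\langle x_1,\dots,x_k\mid r_1,\dots,r_l\rangle$ with $k\ge2$. Take a closed oriented surface of genus $k$, with standard curves $a_i,b_i$. Modulo the $b_i$, its fundamental group is free on the $a_i$. Represent the relators by immersed loops in general position.

At each double point, form the connected sum with a torus, and lead one of the two strands over the new torus. Add one more torus on each loop, and lead the loop over it once. Call the new surface $\varSigma$. The loops have become simple closed curves. They are non-separating, since each crosses some simple closed curve exactly once.

Let $c_1,\dots,c_m$ consist of these curves, the $b_i$, and the two standard curves of each added torus. All of them are non-separating. Killing the standard curves of the added tori undoes the connected sums. Hence $\pi_1(\varSigma)/\langle\!\langle c_1,\dots,c_m\rangle\!\rangle\cong\pi$.

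There is a Lefschetz fibration $X_+$ over the disk with fiber $\varSigma$ and vanishing cycles $c_1,\dots,c_m$, one for each singular fiber. It is obtained from $\varSigma\times D^2$ by attaching $2$-handles along these curves \cite[\S8.2]{GS}. Thus $\pi_1(X_+)\cong\pi$, and $\pi_1(\partial X_+)$ maps onto this group. By van Kampen's theorem the double $X$ of $X_+$ also has fundamental group $\pi$.

The closed $4$-manifold $X$ maps to $S^2$ with oriented fibers, and each of its $2m$ singular fibers has a nodal tube as a neighborhood. We choose these tubes disjoint, with the same $\delta$ and $\rho$ as in the cap. Remove the ball $B$ from each tube, and call the result $X_0$. We still have $\pi_1(X_0)\cong\pi$. Foliate $X_0$ as in Lemma~\ref{lem:node} inside the tubes, and by the fibers elsewhere.

\medskip\noindent\emph{(Step 2; The foliated manifold.)} Foliate $S^1\times X_0$ by the leaves $\{\theta\}\times L$. To each boundary component $S^1\times\partial B$ attach a copy of the cap $E_0$, using the identity on $S^1$ and the gluing of \S\ref{sec:nodes} on $\partial B$. This gives a closed connected $5$-manifold $M$ with a surface foliation $\F$. The circle acts on $M$. It preserves $\F$, and its orbits are nowhere tangent to $\F$.

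Each cap is simply connected by Lemma~\ref{lem:cap}(a), and it is attached along a connected hypersurface whose fundamental group is generated by the circle factor. By van Kampen's theorem,
\[
\pi_1(M)\cong(\mathbb Z\times\pi)/\mathbb Z\cong\pi .
\]

\medskip\noindent\emph{(Step 3; The metric.)} In each cap, remove the preimages of small invariant open tubular neighborhoods of the two exceptional orbits. The circle acts freely on the rest of $M$. The quotient is a compact $4$-manifold $M'$, with a surface foliation tangent to its boundary. Every leaf of $M'$ is either a closed regular fiber of genus at least two without holonomy, or a leaf in a union of two tubes as in Lemma~\ref{lem:glue}. So all leaves are ample.

Away from the tube $S^1\times\T$, the fibers of each copy of $E$ carry their Poincar\'e metrics. These form a smooth leafwise metric (Example~\ref{exmp:bundle}). It is $S^1$-invariant, because the circle acts by biholomorphisms between fibers. Choose closed collars $C\subset\Int C'$ of $\partial M'$ that are unions of fibers. Choose a smooth leafwise metric on $M'$ which is the Poincar\'e metric on $C'$.

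Theorem~\ref{thm:unif} provides a smooth leafwise hyperbolic metric on $M'$ which is the Poincar\'e metric on $C$. Pull it back along the quotient map, and extend it over the removed sets by the Poincar\'e metric. We obtain an $S^1$-invariant smooth leafwise hyperbolic metric on $M$. This proves (a).

\medskip\noindent\emph{(Step 4; The action.)} The metric defines a smooth locally free action of $\PSL$ on the closed $6$-manifold $\hat M$. It commutes with the action of the circle, which is free by Lemma~\ref{lem:cap}(b). So $\PSL$ acts on the closed $5$-manifold
\[
W=\hat M/S^1 .
\]
The circle orbits are nowhere tangent to $\hat\F$, hence this action is again locally free.

The manifold $W$ is the union of the circle bundle $\hat X_0$ and of $2m$ copies of $\hat E_0/S^1$. These copies are simply connected by Lemma~\ref{lem:cap}(b). Each is attached along the restriction of $\hat X_0$ to a $3$-sphere, a connected hypersurface whose fundamental group is generated by the fiber of $\hat X_0\to X_0$. By van Kampen's theorem,
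\[
\pi_1(W)\cong\pi_1(\hat X_0)/\langle\text{fiber}\rangle\cong\pi_1(X_0)\cong\pi .
\]
This proves (b). \qed

\subsection*{Proof of Corollary~\ref{cor:main}}

Necessity is Example~\ref{exmp:low}. For sufficiency, apply the theorem with $\pi$ trivial. For $n=5$ use $W$. For $n\ge7$ use $W\times S^{n-5}$, with the trivial action on the sphere.

For $n=6$, consider $\hat M$. Since $M$ is simply connected, $\pi_1(\hat M)$ is cyclic, generated by a fiber of $\hat M\to M$. The caps contain closed leaves of genus two. In the circle bundle of such a leaf, twice the fiber is null-homologous. Hence twice the fiber is trivial in $\pi_1(\hat M)$. The fiber is an orbit of the rotation subgroup, which generates $\pi_1(\PSL)$. It follows that the universal cover of $\hat M$ is closed, and that the action lifts to a locally free action of the double cover $\SL$. \qed

\section{More examples}\label{sec:more}

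\begin{exmp}[Taut foliations]
Let $\F$ be a taut cooriented foliation of a closed oriented $3$-manifold. Some closed transversal meets every leaf, and it has a neighborhood $S^1\times D^2$ foliated by disks. Replace $D^2$ by a one-holed surface of genus two. The holonomy pseudogroup does not change, and all leaves become ample. By Corollary~\ref{cor:unif}, the holonomy pseudogroup of $\F$ is that of a smooth locally free $\PSL$-action on a closed $4$-manifold.
\end{exmp}

\begin{exmp}[Invariant measures]
The manifold $W$ of Theorem~\ref{thm:main} contains an open set fibered by compact orbits. Multiply the Haar measure on these orbits by a bump density on the base of this fibration. The result is a finite invariant measure with smooth density. Thus even a locally free action that preserves such a measure can live on a simply connected manifold. The action preserves no volume form, however. Since the group is unimodular, an invariant volume form would give a holonomy-invariant transverse volume, and the leaves $\{t=0\}$ have the contraction $t\mapsto e^{-2\pi}t$ in their holonomy.
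\end{exmp}

The following questions are left open.

\begin{prob}
Can $\SL$ act smoothly and locally freely on a closed simply connected manifold while preserving a volume form? Can any other non-compact simple Lie group, not locally isomorphic to $\SL$, act locally freely on such a manifold?
\end{prob}

\begin{prob}
Is every oriented plane field on a closed manifold of large dimension homotopic to a foliation with ample leaves? By Corollary~\ref{cor:unif}, a positive answer would be a Thurston theorem for flat Cartan connections of type $\mathfrak{sl}(2,\R)$.
\end{prob}

\begin{prob}
Does some closed simply connected $4$-manifold carry a foliation by hyperbolic surfaces? Dimension three is excluded by Novikov's theorem \cite{Nov}, and Theorem~\ref{thm:main}(a) settles dimension five. In dimension four our construction gives only the orbifold $M/S^1$.
\end{prob}

\appendix

\section{A right inverse that preserves supports}

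Let $\varSigma$ be a compact connected subsurface, with smooth boundary, of an oriented surface $\varSigma^+$. Let $(\mathcal V,\nabla)$ be a flat vector bundle over $\varSigma^+$. Write $\Omega^j_k$ for the space of $\mathcal V$-valued $j$-forms of class $W^{k,4}$ on $\varSigma^+$ that vanish outside $\varSigma$.

We use Bogovski\u\i's operator in the following form \cite{Bog}, \cite[\S3]{CM}. Let $Q\subset\R^2$ be a compact convex set, and let $\theta$ be a smooth two-form of integral one supported in the interior of $Q$. There is a linear operator $T$, taking two-forms supported in $Q$ to one-forms supported in $Q$, such that
\[
dTf=f-\theta\int f ,
\]
and such that $T$ is bounded from $W^{k,4}(\R^2)$ to $W^{k+1,4}(\R^2)$ on those forms, for every $k\ge0$.

\begin{lem}\label{lem:inverse}
Suppose that $\mathcal V^*$ has no non-zero parallel section over $\varSigma$. Then there is a linear map $R\colon\Omega^2_0\to\Omega^1_1$ with $d_\nabla R=\mathrm{id}$ which is bounded from $\Omega^2_k$ to $\Omega^1_{k+1}$ for every $k\ge0$.
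\end{lem}

\begin{proof}
Cover $\varSigma$ by finitely many open coordinate disks $O_i$, each relatively compact in a chart in which $\varSigma\cap\overline{O_i}$ is a closed disk or half-disk. Trivialize $\mathcal V$ over these charts by parallel sections. Let $T_i$ be Bogovski\u\i's operator for $\varSigma\cap\overline{O_i}$, applied componentwise. Choose smooth functions $\psi_i$, with support in $O_i$, whose sum is $1$ on $\varSigma$. Put $Tf=\sum_iT_i(\psi_if)$.

This operator is bounded from $\Omega^2_k$ to $\Omega^1_{k+1}$ for all $k$, and
\[
d_\nabla Tf=f-\sum_j\ell_j(f)\,\theta_j .
\]
The sum is finite, the $\ell_j$ are bounded linear functionals on $\Omega^2_0$, and the $\theta_j$ are smooth $\mathcal V$-valued forms with compact support in $\Int\varSigma$. By Poincar\'e duality,
\[
H^2_c(\Int\varSigma;\mathcal V)\cong H^0(\Int\varSigma;\mathcal V^*)^*=0 .
\]
Hence $\theta_j=d_\nabla\beta_j$, with $\beta_j$ smooth and compactly supported in $\Int\varSigma$. Take $Rf=Tf+\sum_j\ell_j(f)\beta_j$.
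\end{proof}

\end{document}
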